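\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Jh}{\mathcal{J}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Rh}{\mathcal{R}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ks}{K_{1}^{\mathrm{s}}}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\bn}{\par\medskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stmt}[1]{\noindent{\sc #1:}\ \itshape}{\par}
\newenvironment{nproof}{\par\smallskip\noindent{\sc Proof:}}{\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

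\begin{document}

\title[Non-classification in real rank zero]{Simple nuclear $C^{*}$-algebras of real rank zero are not classified by the Cuntz semigroup and $KK$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{section}{-1}

\begin{abstract}
We construct continuum many simple, separable, unital, nuclear, quasidiagonal $C^{*}$-algebras of real rank zero, no two of which are stably isomorphic. They all have the same Elliott invariant, the same Murray--von Neumann semigroup and the same Cuntz semigroup, and they are $KK$-equivalent in a compatible way. Hence $\Zh$-stability cannot be removed from the classification of real rank zero algebras by recording complete information on the comparison of projections or of positive elements. The algebras are distinguished by the position, inside $K_{1}$, of the classes which can be represented in every nonzero corner.
\end{abstract}

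\maketitle

\section{Introduction}

Elliott's classification program began with $C^{*}$-algebras of real rank zero \cite{El}, where there are enough projections for $K$-theory to determine the traces. Building on Lin's theorem \cite{Li}, Winter \cite{W} classified the simple, separable, unital algebras of real rank zero which have locally finite decomposition rank, satisfy the Universal Coefficient Theorem (UCT) and absorb the Jiang--Su algebra $\Zh$. His point was that $\Zh$-stability can take the place of any restriction on dimension growth. This raises the question of what survives of classification in real rank zero once $\Zh$-stability is dropped as well. The counterexamples of R{\o}rdam \cite{R1} and Toms \cite{To} do not answer it, since their real rank is positive.

Two recent developments have made the question precise. First, the Toms--Winter conjecture has been proved: a simple, separable, nuclear, nonelementary $C^{*}$-algebra is $\Zh$-stable if and only if it has strict comparison (see \cite{OA}, \cite{Th} and \cite{E+}). Second, An, Gong and Liu have shown that real rank zero does not force $\Zh$-stability. They found simple nuclear algebras of real rank zero with perforated $K_{0}$-group, with both finite and infinite projections \cite{AGL1}, and with stable rank two \cite{AGL2}.

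Each of these phenomena can be read off from the Murray--von Neumann semigroup $V(A)$, just as the example of Toms is detected by the Cuntz semigroup $\Cu(A)$. It is therefore natural to hope that simple nuclear algebras of real rank zero are classified, with no regularity hypothesis, once $V(A)$ or $\Cu(A)$ is added to the Elliott invariant. We show that this is false, even for stably finite algebras, and even if one asks for a $KK$-equivalence in place of an isomorphism of $K$-groups. For each set $S$ of primes greater than $3$ we construct a simple, separable, unital, nuclear, quasidiagonal $C^{*}$-algebra $A_{S}$ of real rank zero. All the invariants just mentioned are independent of $S$, but $S$ can be recovered from $A_{S}\otimes\Kh$.

The distinguishing invariant comes from the subgroup $\Ks(A)\subset K_{1}(A)$ of classes which are represented by a unitary in every nonzero corner. In our examples the groups $K_{1}(A_{S})$, $\Ks(A_{S})$ and $K_{1}(A_{S})/\Ks(A_{S})$ are each independent of $S$ up to isomorphism. Only the extension which they form varies.

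Our construction owes a great deal to An, Gong and Liu. We use their algebra of matrix sequences from \cite{AGL1} as a black box. From \cite{AGL2} we take the odometer crossed product, the argument which gives real rank zero, the residually finite-dimensional extension, and the use of very small finite-dimensional summands to obtain simplicity. The index estimate in Proposition \ref{corners} is a variant of the argument for \cite[Lemma 3.1]{AGL2}. We add an equivariant retraction of the coefficient algebra onto a UHF algebra, the exact computation of the $K_{1}$-classes carried by small corners, and a way of twisting the connecting maps which changes neither $V$ nor the $KK$-type of the limit. For nonsimple algebras it is well known that one has to record how the $K$-theory of ideals sits inside that of the algebra (cf.\ \cite{El}, \cite{Go}, \cite{DL}). Here the corners of a simple algebra play the role of the ideals.

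The examples do not have stable rank one, so they say nothing about classification under that additional hypothesis. We also do not know whether they satisfy the UCT or have locally finite decomposition rank. The $KK$-equivalences are constructed directly, so a failure of the UCT could not account for the difference between the algebras.

Section 1 introduces the invariant. Section 2 contains the main theorem and its consequences, and Section 3 describes the idea of the proof. In Sections 4 and 5 we prepare the building blocks and study the unitaries in their corners. The inductive limits are constructed and analyzed in Section 6.

\section{Small $K_{1}$-classes}

In this section we define the invariant and describe the groups on which it will be evaluated. We write $p\precsim q$ for Murray--von Neumann subequivalence of projections, and $d\cdot p$ for the direct sum of $d$ copies of $p$.

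\bn\label{d-small}
\begin{stmt}{Definition}
Let $A$ be a simple unital $C^{*}$-algebra. For a nonzero projection $p\in A\otimes\Kh$, let $K_{1}(A;p)$ be the image in $K_{1}(A)$ of the unitary group of $p(A\otimes\Kh)p$. We call the elements of
\[
\Ks(A):=\bigcap_{p\neq0}K_{1}(A;p)
\]
small, and we set
\[
\Delta(A):=K_{1}(A)\Big/\Big(\Ks(A)+\bigcap_{j\geq1}3^{j}K_{1}(A)\Big).
\]
\end{stmt}

Clearly $K_{1}(A;p)\subset K_{1}(A;p')$ if $p\precsim p'$. Up to isomorphism, $\Delta(A)$ depends only on $A\otimes\Kh$.

\bn\label{regular}
We shall repeatedly use Rieffel's theorem that the natural map $\GL(G)/\GL_{0}(G)\to K_{1}(G)$ is bijective if $G$ is a unital $C^{*}$-algebra of stable rank one \cite{Ri1,Ri2}. It follows that every class in $K_{1}(G)$ is represented by a unitary in any given full corner of $G\otimes\Kh$.

\smallskip
\begin{stmt}{Proposition}
Let $A$ be simple and unital. If $A$ has stable rank one, is purely infinite, or is $\Zh$-stable, then $\Ks(A)=K_{1}(A)$.
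\end{stmt}

\begin{nproof}
The first case has just been noted. Corners of a purely infinite simple algebra are again purely infinite and simple, so their unitary groups map onto $K_{1}$ by \cite{Cu}. A simple unital $\Zh$-stable algebra falls under one of these two cases; see \cite{R2}.
\end{nproof}

\bn\label{groups}
{\sc Example:} Let $m\geq1$ be prime to $3$. Then $\Z[\frac13]/m\Z[\frac13]=\Z/m$, and we may define
\[
G_{m}:=\{(h,c)\in\Z[\tfrac13]\oplus\Z\mid h\equiv c \bmod m\},\qquad z:=(0,m)\in G_{m}.
\]
This group is the direct sum of $m\Z[\frac13]\oplus0$ and $\Z\cdot(1,1)$, and the first summand equals $\bigcap_{j}3^{j}G_{m}$. Hence
\begin{equation}\label{e-G}
G_{m}\cong\Z[\tfrac13]\oplus\Z,\qquad G_{m}/\Z z\cong\Z[\tfrac13],\qquad G_{m}\Big/\Big(\Z z+\bigcap_{j}3^{j}G_{m}\Big)\cong\Z/m.
\end{equation}
For $k\geq0$ let $c_{k}\in\{0,\ldots,m-1\}$ satisfy $3^{k}c_{k}\equiv1\bmod m$, and put $g_{k}:=(3^{-k},c_{k})$. Then $G_{m}$ is the increasing union of the groups $\Z g_{k}\oplus\Z z$. For $k<l$ we have
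\begin{equation}\label{e-eps}
g_{k}=3^{l-k}g_{l}+\varepsilon(m;k,l)\,z,\qquad\text{where }\ \varepsilon(m;k,l):=\frac{c_{k}-3^{l-k}c_{l}}{m}\in\Z.
\end{equation}

\section{The main theorem and some consequences}

\bn\label{main}
\begin{stmt}{Theorem}
For each set $S$ of primes greater than $3$ there is a simple, separable, unital, nuclear and quasidiagonal $C^{*}$-algebra $A_{S}$ of real rank zero, such that the following hold.
\begin{itemize}
\item[(i)] For any $S$ and $S'$ there is an isomorphism $V(A_{S})\cong V(A_{S'})$ which preserves the class of the unit.
\item[(ii)] The resulting isomorphism $K_{0}(A_{S})\cong K_{0}(A_{S'})$ is induced by an invertible element of $KK(A_{S},A_{S'})$.
\item[(iii)] $\Ks(A_{S})\neq K_{1}(A_{S})$, and $\Delta(A_{S})\cong\bigoplus_{\ell\in S}\Z/\ell$.
\end{itemize}
In particular, $A_{S}\otimes\Kh\not\cong A_{S'}\otimes\Kh$ whenever $S\neq S'$.
\end{stmt}

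The proof is given in Section 6.

\bn\label{cor}
\begin{stmt}{Corollary}
There are continuum many pairwise non-isomorphic simple, separable, unital, nuclear, stably finite $C^{*}$-algebras of real rank zero which have isomorphic Elliott invariants, isomorphic total $K$-theory and isomorphic Cuntz semigroups. The isomorphisms preserve the class of the unit and are compatible with each other on classes of projections.
\end{stmt}

\begin{nproof}
Unital quasidiagonal algebras are stably finite. By \ref{main}(i) and (ii) there is an isomorphism of total $K$-theory whose $K_{0}$-component preserves the order and the unit. For a unital exact algebra of real rank zero, the pairing identifies the tracial state space with the state space of $K_{0}$ (\cite{BH}, \cite{Ha}). So the Elliott invariants are isomorphic.

In real rank zero, every Cuntz class is the supremum of an increasing sequence of classes of projections, and the latter are compact. Therefore $\Cu(A_{S})$ is the completion of $V(A_{S})$ under increasing sequences (cf.\ \cite{ABP}), and the isomorphism in \ref{main}(i) extends to the Cuntz semigroups.
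\end{nproof}

\bn
{\sc Remarks:} (i) The $A_{S}$ have the same radius of comparison, as this is computed from the Cuntz semigroup and the unit. They also have the same stable rank, which in real rank zero is determined by $V$ and the unit \cite{AGOP}. By Proposition \ref{regular}, this stable rank is not one, and no $A_{S}$ is $\Zh$-stable.

(ii) Either all of the $A_{S}$ satisfy the UCT or none does. The only ingredient for which we cannot verify it is the algebra $D$ of Proposition \ref{coeff}.

\section{The construction: an outline}

\bn
Let $\alpha$ be an automorphism of a unital $C^{*}$-algebra $D$. A unitary over the crossed product acts on $\ell^{2}(\Z,D)$. Its Toeplitz index in $K_{0}(D)$ measures what it transports across a cut in $\Z$, and does not depend on the position of the cut. If the unitary lies in the corner of a projection $q\in D$, then the index is dominated by a finite sum of translates $\alpha^{j}(q)$, with $j$ near the cut.

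We choose $D$ with an $\alpha$-invariant retraction onto a UHF subalgebra $E$, in such a way that no sum of distinct translates of $q$ dominates a nonzero projection of $E$. After an odometer has been incorporated, the crossed product $B$ satisfies $K_{1}(B)=\Z[\frac13]\oplus T$. Corners below $q$ carry only classes from $T$, and full ones carry all of $T$. We shall not need to compute $T$.

\bn
Next we adjoin a circle algebra, whose generator $z$ will be small in the limit. The retraction maps the finite stages of $B$ onto circle algebras. So a connecting map may send the $k$-th generator of $\Z[\frac13]$ to itself plus any multiple of $z$. These multiples are invisible to $V$, because vector bundles over the circle are trivial.

If the multiples are chosen as in (\ref{e-eps}), then $\Z[\frac13]$ and $z$ combine to form $G_{m}$. By (\ref{e-G}) the abstract group does not depend on $m$, and this will also be true of the $KK$-type. However, the position of the small subgroup $\Z z$ does depend on $m$. We use one such pair of blocks for each prime.

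\bn
To make the limit simple and of real rank zero, we replace $B$ by a residually finite-dimensional extension and add finite-dimensional representations to the connecting maps. Their multiplicity projections must be full. They must also be so small that all of them together fit under $q$, since otherwise the index estimate would be lost. This is compatible with real rank zero because Lemma \ref{gap} requires only one full summand, however small.

\section{The coefficient algebra}

We recall the algebra of An, Gong and Liu and then pass to a separable subalgebra with an equivariant retraction.

\bn\label{agl}
Let $Z$ be a compact Hausdorff space and $N_{s}:=2\cdot3^{s}$ for $s\geq0$. Consider the bounded sequences $(a_{s})\in\prod_{s}M_{N_{s}}(C(Z))$ for which there is $\nu\in\N$ with the following property: for all $s$ and all $1\leq i<N_{s}$, both off-diagonal blocks of $a_{s}$ with respect to $\C^{i}\oplus\C^{N_{s}-i}$ factor through $C(Z)^{\nu}$. Their closure is a unital $C^{*}$-algebra $\Rh(Z)$.

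Let $\Jh(Z)$ be the closure of the set of sequences in $\Rh(Z)$ for which all the $a_{s}$ themselves factor through $C(Z)^{\nu}$, for some $\nu$ independent of $s$. This is a proper ideal containing the finitely supported sequences. Put $\Dh(Z):=\Rh(Z)/\Jh(Z)$. The construction is contravariantly functorial in $Z$.

The next result is \cite[Proposition 6.1]{AGL1}, in the form recorded in the proof of \cite[Proposition 2.1]{AGL2}.

\smallskip
\begin{stmt}{Theorem}
If $Z$ is a countably infinite product of real projective planes, then $\Dh(Z)$ is nuclear and has real rank zero and stable rank one.
\end{stmt}

\bn\label{setup}
{\sc Notation:} Let $Y:=\R\mathbb{P}^{2}$, fix $y_{0}\in Y$, and let $X:=Y^{\N\times\Z}$, with coordinates $x_{i,j}$. We call $j$ the column of $x_{i,j}$. The shift of columns induces an automorphism $\alpha$ of $\Dh(X)$, which replaces $x_{i,j}$ by $x_{i,j+1}$. We regard $\Dh(\mathrm{pt})$ as the subalgebra of constants in $\Dh(X)$. Evaluation at the point all of whose coordinates are $y_{0}$ gives a retraction $\ev:\Dh(X)\to\Dh(\mathrm{pt})$ with $\ev\circ\alpha=\ev$.

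For a nonempty finite set $F\subset\Z$, let $\Dh_{F}\subset\Dh(X)$ be the image of $\Dh(Y^{\N\times F})$. The latter algebra is embedded, since the coordinate projection has a section. Let $\theta_{F}$ be the endomorphism of $\Dh(X)$ obtained by setting all coordinates with column in $F$ equal to $y_{0}$. Then $\ev\circ\theta_{F}=\ev$, $\alpha(\Dh_{F})=\Dh_{F+1}$, and
\begin{equation}\label{e-theta}
\theta_{F}=\ev\ \text{ on }\Dh_{F},\qquad\theta_{F}=\mathrm{id}\ \text{ on }\Dh_{F'}\ \text{ if }F\cap F'=\emptyset.
\end{equation}

Repeating a matrix along the diagonal embeds $M_{2\cdot3^{k}}$ unitally in $\Dh(\mathrm{pt})$. Denote the image by $E_{k}$. These algebras increase, and $E:=\overline{\bigcup_{k}E_{k}}$ is a UHF algebra which is fixed pointwise by $\alpha$.

Let $\lambda$ be the complexified tautological line bundle over $Y$. As $\lambda\oplus\lambda$ is trivial, $\lambda$ is represented by a projection $b\in M_{2}(C(Y))$ with $b\sim1-b$. Let $q\in\Dh_{\{0\}}$ be the class of the sequence
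\[
q_{s}:=\diag\big(b(x_{1,0}),\ldots,b(x_{3^{s},0})\big).
\]
In the same way, a partial isometry between $b$ and $1-b$ yields a partial isometry $w_{0}\in\Dh_{\{0\}}$ between $q$ and $1-q$. Both $\ev(q)$ and $\ev(w_{0})$ lie in $E_{0}$.

\bn\label{euler}
For $f=1$ the following lemma is contained in the proof of \cite[Proposition 2.1]{AGL2}, and we use the same argument.

\smallskip
\begin{stmt}{Lemma}
If $f\in E_{k}$ is a nonzero projection and $J\subset\Z$ is finite, then $[f]\not\leq\sum_{j\in J}[\alpha^{j}(q)]$ in $K_{0}(\Dh(X))$.
\end{stmt}

\begin{nproof}
Suppose that the inequality holds. By stable rank one, $f\precsim\bigoplus_{j\in J}\alpha^{j}(q)$. For $s\geq k$, the $s$-th term $f_{s}$ of the obvious lift of $f$ is a constant projection of rank $d_{s}\geq3^{s-k}$. The $s$-th term $p_{s}$ of the obvious lift of the right hand side represents the sum $\xi_{s}$ of the pullbacks of $\lambda$ under $r:=3^{s}|J|$ distinct coordinates.

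Lift the implementing partial isometry to a sequence $(v_{s})$ with $v_{s}=p_{s}v_{s}f_{s}$. Since $(f_{s}-v_{s}^{*}v_{s})\in\Jh(X)$, there are $\nu\in\N$ and matrices $a_{s},a_{s}'$ over $C(X)$ such that $a_{s}'$ has $\nu$ rows and
\[
\|f_{s}-v_{s}^{*}v_{s}-a_{s}a_{s}'\|<1.
\]
Thus, at each point of $X$, no nonzero vector in the range of $f_{s}$ is annihilated by both $v_{s}$ and $a_{s}'$. Restrict to the copy of $Y^{r}$ given by the $r$ coordinates above. There the trivial bundle of rank $d_{s}$ embeds in $\xi_{s}\oplus\C^{\nu}$.

The total Stiefel--Whitney class of $\lambda$ is $1+t^{2}$, where $t$ generates $H^{1}(Y;\Z/2)$. So the complement of the embedded bundle has Stiefel--Whitney class $t_{1}^{2}\cdots t_{r}^{2}\neq0$ in degree $2r$. Its real rank is $2(r+\nu-d_{s})$, whence $d_{s}\leq\nu$. This fails for large $s$.
\end{nproof}

\bn\label{coeff}
\begin{stmt}{Proposition}
There is a separable, nuclear $C^{*}$-subalgebra $D\subset\Dh(X)$ of real rank zero and stable rank one such that $\alpha(D)=D$, $\ev(D)=E\subset D$, $q$ is a full projection of $D$, and the following hold for every $x\in K_{0}(D)$.
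\begin{itemize}
\item[(i)] If $x$ is fixed by a nonzero power of $\alpha_{*}$, then $x=\ev_{*}(x)$ in $K_{0}(D)$.
\item[(ii)] If there is $w\geq1$ such that $x\leq\sum_{j=n}^{n+w-1}[\alpha^{j}(q)]$ for all $n\in\Z$, then $\ev_{*}(x)\leq0$ in $K_{0}(E)$.
\end{itemize}
\end{stmt}

\begin{nproof}
By Theorem \ref{agl}, the inductive limit $\overline{\bigcup_{F}\Dh_{F}}$ is nuclear and has real rank zero and stable rank one. Let $\Dh'$ be the preimage of $E$ under the restriction of $\ev$ to this limit. It is a split extension of $E$ by an ideal which has these three properties. So $\Dh'$ has them too; see \cite[Theorem 3.14]{BP} for the real rank and \cite[Theorem 4.11]{Ri1} for the stable rank.

The algebra $\Dh'$ contains $E$, $q$ and $w_{0}$, and it is invariant under the countably many maps $\alpha^{\pm1}$ and $\theta_{F}$. The three properties are separably inheritable in the sense of \cite[II.8.5]{Bl}. Start from $C^{*}(E,q,w_{0})$, and alternately enlarge to a separable subalgebra of $\Dh'$ with the three properties and to one which is invariant under these maps. Let $D$ be the closure of the union. Since $w_{0}\in D$, the projection $q$ is full.

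Let $p$ be a projection over $D$. It lies within $\frac14$ of a matrix over some $\Dh_{F}$. By (\ref{e-theta}) we have $\|\theta_{F}(p)-\ev(p)\|<1$, and $\|\theta_{F}\alpha^{n}(p)-\alpha^{n}(p)\|<1$ for all large $n$. Consequently, for each $x\in K_{0}(D)$ there is $F$ such that
\[
(\theta_{F})_{*}(x)=\ev_{*}(x)\qquad\text{and}\qquad(\theta_{F})_{*}\alpha_{*}^{n}(x)=\alpha_{*}^{n}(x)\ \text{ for all large }n.
\]
Taking $n$ to be a large period of $x$ proves (i).

For (ii), apply $(\theta_{F})_{*}$ to the inequality, with $n>\max F$. This gives $\ev_{*}(x)\leq\sum_{j=n}^{n+w-1}[\alpha^{j}(q)]$. The group $K_{0}(E)$ is totally ordered, and each nonzero positive element dominates the class of a nonzero projection in some $E_{k}$. So Lemma \ref{euler} forces $\ev_{*}(x)\leq0$.
\end{nproof}

\bn\label{divide}
Put $D_{k}:=\{a\in D\mid\ev(a)\in E_{k}\}$. These are $\alpha$-invariant nuclear subalgebras. Since $D$ is the sum of $E$ and the kernel of $\ev|_{D}$, they increase to a dense subalgebra of $D$.

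\smallskip
\begin{stmt}{Lemma}
For each full projection $e\in D$ and each $d\in\N$ there is a projection $e'\in\bigcup_{k}D_{k}$ which is full in $D$ and satisfies $d\cdot e'\precsim e$.
\end{stmt}

\begin{nproof}
As $D$ contains $E$ unitally, neither $D$ nor its full corner $eDe$ has a nonzero finite-dimensional representation. By \cite[Proposition 5.7]{PR}, a unital algebra of real rank zero with this property admits a full $*$-homomorphism from $M_{d}$. Take the image of a minimal projection and perturb it into some $D_{k}$.
\end{nproof}

\section{Corners of an odometer crossed product}

The main result of this section is Proposition \ref{corners}. Lemmas \ref{gap} and \ref{extension} adapt arguments from \cite{AGL2} to our coefficient algebra.

\bn\label{crossed}
{\sc Notation:} Let $\Omega$ be the group of $2$-adic integers and
\[
B:=C(\Omega,D)\rtimes_{\beta}\Z,\qquad\beta(f)(t):=\alpha^{-1}(f(t-1)).
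\]
Let $u$ be the implementing unitary, and identify $D$ with the constant functions. The algebra $B$ is separable, unital and nuclear. It has the subalgebras
\[
B_{k}:=C(\Z/2^{k},D_{k})\rtimes\Z,\qquad C_{k}:=C(\Z/2^{k},E_{k})\rtimes\Z,\qquad C:=C(\Omega,E)\rtimes\Z,
\]
and $B=\overline{\bigcup_{k}B_{k}}$, $C=\overline{\bigcup_{k}C_{k}}$. The map $\ev$ induces a retraction $\ev:B\to C$ which sends $B_{k}$ onto $C_{k}$.

We identify $C_{k}$ with $M_{2^{k}}(C(\T))\otimes E_{k}$ in the standard way. Let $\chi$ be the characteristic function of $2^{k}\Omega$, and let $f_{k}$ be a minimal projection of $E_{k}$. Then $K_{1}(C_{k})\cong\Z$ is generated by the class
\[
b_{k}:=[u^{2^{k}}\chi f_{k}+1-\chi f_{k}],
\]
which has winding number one. Put
\[
T_{k}:=\ker\big(\ev_{*}:K_{1}(B_{k})\to K_{1}(C_{k})\big),\qquad T:=\ker\big(\ev_{*}:K_{1}(B)\to K_{1}(C)\big).
\]
Then $K_{1}(B_{k})=T_{k}\oplus\Z b_{k}$ and $T=\varinjlim T_{k}$.

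\bn\label{index}
The algebra $B$ acts on the Hilbert $D$-module $\ell^{2}(\Z,D)$ by
\[
(f\xi)(j)=\alpha^{j}(f(j))\xi(j),\qquad(u\xi)(j)=\xi(j-1).
\]
The projection onto the coordinates $j\geq n$ commutes with $B$ modulo compact module operators, and any two of these projections differ by a compact operator. So the compression of an invertible matrix over $B$ is Fredholm, with an index that does not depend on $n$. This defines a homomorphism
\[
\ind:K_{1}(B)\to K_{0}(D).
\]
In the same way we obtain $\ind:K_{1}(C)\to K_{0}(E)$, and $\ev_{*}\circ\ind=\ind\circ\ev_{*}$.

The unitary defining $b_{k}$ compresses to an isometry with cokernel $f_{k}E$, so $\ind(b_{k})=-[f_{k}]$. It follows that $\ind$ is injective on each $K_{1}(C_{k})$, and hence on $K_{1}(C)$. It also follows that $K_{1}(C_{k})\to K_{1}(C)$ is injective and that
\begin{equation}\label{e-b}
b_{k}=3^{l-k}b_{l}\quad\text{in }K_{1}(C_{l})\qquad(k<l).
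\end{equation}

\bn\label{corners}
\begin{stmt}{Proposition}
Let $R\in M_{t}(D)$ be a projection.
\begin{itemize}
\item[(i)] If $R\precsim q$ over $D$, then the $K_{1}$-class of every unitary in $RM_{t}(B)R$ belongs to $T$.
\item[(ii)] If $R$ is full in $M_{t}(D)$, then every element of $T$ is the class of a unitary in $RM_{t}(B)R$.
\end{itemize}
\end{stmt}

\begin{nproof}
(i) Let $v$ be a unitary in the corner. Choose $a=\sum_{|i|\leq w}a_{i}u^{i}$ in the corner, with $w\geq1$, $a_{i}\in M_{t}(C(\Omega,D))$ and $\|a-v\|<1$. Then $a$ is invertible there and $[a]=[v]$. It acts invertibly on the range of $R$, which is
\[
\Eh:=\bigoplus_{j\in\Z}\alpha^{j}(R)D^{t}.
\]
Let $\Eh_{n}$ be the sum of the terms with $j\geq n$. Then $\ind[v]$ is the index of the compression of $a$ to $\Eh_{n}$.

Since $a\Eh_{n+w}\subset\Eh_{n}$, this compression agrees with $a$ on $\Eh_{n+w}$. Its restriction $\Eh_{n+w}\to\Eh_{n}$ is therefore a Fredholm operator which is bounded below. The range of the restriction has a finitely generated projective orthogonal complement $M$. By additivity of the index,
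\[
\ind[v]=\sum_{j=n}^{n+w-1}[\alpha^{j}(R)]-[M]\leq\sum_{j=n}^{n+w-1}[\alpha^{j}(q)].
\]
This holds for all $n$, so $\ev_{*}\ind[v]\leq0$ by Proposition \ref{coeff}(ii). The same applies to $v^{*}$. Hence $\ind(\ev_{*}[v])=0$, and $\ev_{*}[v]=0$ by \ref{index}.

(ii) Let $x\in T$, and let $\partial$ be the boundary map of the Pimsner--Voiculescu sequence. Then $\partial x\in K_{0}(C(\Omega,D))$ is a locally constant, $\beta_{*}$-invariant function $\Omega\to K_{0}(D)$. It is constant on the cosets of some $2^{k}\Omega$, so each of its values is fixed by $\alpha_{*}^{2^{k}}$. Regard $\ev$ as an equivariant endomorphism of $D$. Proposition \ref{coeff}(i) and naturality give
\[
\partial x=\ev_{*}\partial x=\partial\,\ev_{*}x=0.
\]
So $x$ comes from $K_{1}(C(\Omega,D))$. This algebra has stable rank one and $R$ is full over it, so the assertion follows from \ref{regular}.
\end{nproof}

\bn\label{gap}
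The next lemma is \cite[Lemma 3.2]{AGL2}. It is stated there for a different coefficient algebra, so we include the proof given by its authors. It uses the theorem of Kachkovskiy and Safarov \cite[Theorem 1.1]{KS}: there is a universal constant $c_{0}$ such that, in any unital $C^{*}$-algebra $G$ of real rank zero, the distance from an element $a$ to the normal elements with finite spectrum is at most
\[
c_{0}\Big(\|[a,a^{*}]\|^{1/2}+\sup_{\mu\in\C}\dist(a-\mu,\GL_{0}(G))\Big).
\]

\begin{stmt}{Lemma}
Let $R\in M_{t}(D)$ and $e\in D$ be projections, with $e$ full, and put $p:=R\oplus e$. If $x\in RM_{t}(B)R$ is self-adjoint, then $x\oplus0$ is a limit of invertible self-adjoint elements of $pM_{t+1}(B)p$.
\end{stmt}

\begin{nproof}
It suffices to find self-adjoint contractions $y\in eBe$ for which $x\oplus y$ is arbitrarily close to an invertible self-adjoint element. Indeed, one can then multiply on both sides by $R\oplus\delta e$ with $\delta>0$ small. We may assume that $\|x\|\leq1$ and $x=\sum_{|i|\leq w}a_{i}u^{i}$ with locally constant coefficients.

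Let $k>w$ be a large power of $2$ such that the $a_{i}$ are constant on cosets of $k\Omega$, and put $N:=k^{2}$. For $0\leq j<N$, let $\chi_{j}$ be the characteristic function of $j+N\Omega$, and write $j=j'k+j''$ with $0\leq j',j''<k$. Define
\[
d:=\sum_{j}\frac{j'}{k-1}\,\chi_{j}p,\qquad y:=\sum_{j}\Big(\frac{2j''}{k-1}-1\Big)\chi_{j}e.
\]
The elements $u^{i}\chi_{0}au^{-j}$, with $0\leq i,j<N$ and $a\in M_{t+1}(D)$, span a unital subalgebra $F\cong M_{N(t+1)}(D)$ of $M_{t+1}(B)$. It contains $p$ and $d$, and it is normalized by $v:=u^{N}$. In the representation of \ref{index} it acts faithfully, by operators which are block diagonal for the intervals $[iN,(i+1)N)$. Separating the diagonal blocks of $x\oplus y$ from the others, we obtain
\[
x\oplus y=h+cv^{*}+vc^{*}.
\]
Here $h$ is a self-adjoint contraction in $G:=pFp$, and $c\in F$ is a contraction with $cv^{*}=p_{+}cv^{*}p_{-}$, where $p_{-}:=\sum_{j<w}\chi_{j}p$ and $p_{+}:=\sum_{j\geq N-w}\chi_{j}p$. The algebra $G$ has real rank zero and stable rank one. Since $h$ has at most $2w+1$ nonzero diagonals, $\|[d,h]\|\leq(2w+1)/(k-1)$.

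Put $a:=d+\mathrm{i}h$. We claim that $\dist(a-\mu,\GL_{0}(G))\leq2/(k-1)$ for all $\mu\in\C$. If $\mu\notin[0,1]+\mathrm{i}[-1,1]$, then a scalar multiple of $a-\mu$ has positive invertible real part, so $a-\mu\in\GL_{0}(G)$. Otherwise there is $j$ such that $g:=\chi_{j}(0\oplus e)$ satisfies $\|(a-\mu)g\|\leq2/(k-1)$. This projection is full in $G$ and commutes with $a$. Approximate $(a-\mu)(p-g)$ by an invertible element $a'$ of $(p-g)G(p-g)$. By \ref{regular} there is a unitary $a''\in gGg$ with $[a'']=-[a']$ in $K_{1}(G)$, and then $a'+\delta a''\in\GL_{0}(G)$ for all $\delta>0$. This proves the claim.

We write $\approx$ for equality up to an error which tends to zero as $k\to\infty$. The theorem quoted above yields commuting self-adjoint elements $d'\approx d$ and $h'\approx h$ in $G$ with finite spectrum. Let $r$ be the spectral projection of $d'$ for $[\frac12,\infty)$, and put $s:=p-r$. Then $[r,h]\approx0$. As $dp_{-}=0$ and $dp_{+}=p_{+}$, we also have $rp_{-}\approx0$ and $sp_{+}\approx0$. Therefore
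\[
x\oplus y\approx rhr+shs+rcv^{*}s+svc^{*}r=W^{*}\begin{pmatrix}h&c\\c^{*}&v^{*}hv\end{pmatrix}W,\qquad W:=\begin{pmatrix}r\\v^{*}s\end{pmatrix}.
\]
Now $W^{*}W=p$ and $WW^{*}=r\oplus v^{*}sv\in M_{2}(F)$. So $W^{*}M_{2}(F)W$ is a $C^{*}$-algebra of real rank zero with unit $p$. In it we can approximate the displayed element by an invertible self-adjoint one.
\end{nproof}

\bn\label{extension}
We now pass to a residually finite-dimensional extension, as in \cite[Section 4]{AGL2}. Parts (iii) and (iv) below correspond to \cite[Lemma 4.1]{AGL2}.

\smallskip
\begin{stmt}{Lemma}
There are a separable, unital, residually finite-dimensional $C^{*}$-algebra $L$ and a surjection $\rho:L\to B$ with AF kernel $I$ such that the following hold, where $L_{k}:=\rho^{-1}(B_{k})$.
\begin{itemize}
\item[(i)] $\rho_{*}:K_{1}(L_{k})\to K_{1}(B_{k})$ is an isomorphism.
\item[(ii)] If $Q\in L_{k}$ is a projection, then every unitary of $\rho(Q)B_{k}\rho(Q)$ lifts to a unitary of $QL_{k}Q$.
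\item[(iii)] Every full projection of $B$ lifts to a full projection of $L$.
\item[(iv)] Let $P\in M_{t}(L)$ be a projection and let $x\in PM_{t}(L)P$ be self-adjoint. If $\rho(x)$ is a limit of invertible self-adjoint elements of the corner of $\rho(P)$, then $x$ is such a limit in the corner of $P$.
\end{itemize}
\end{stmt}

\begin{nproof}
Roch's algebra of finite sections of $\Oh_{2}$ is a separable unital subalgebra of a product of matrix algebras, and it maps onto $\Oh_{2}$ with AF kernel $I$ (\cite{Ro}; see \cite[Section 4]{AGL2}). Embed $B$ unitally in $\Oh_{2}$ by \cite{KP}, and let $L$ be its preimage.

The index map $K_{1}(B_{k})\to K_{0}(I)$ factors through $K_{1}(\Oh_{2})=0$, and $K_{1}(I)=0$. This proves (i).

In (ii), the unitary lifts to a partial isometry in $QL_{k}Q$, because $QIQ$ has an approximate unit of projections. The two defect projections have the same class in $K_{0}(I)$, as the index map vanishes. Since $I$ is AF they are equivalent, so the partial isometry extends to a unitary lift.

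If $e\in B$ is a full projection, then $\rho^{-1}(\C e)$ is AF by \cite{Br}, and it generates $L$ as an ideal. In an increasing approximate unit of projections of this AF algebra, all late terms lift $e$ and are full in the unital algebra $L$. This proves (iii).

For (iv), we may assume after a small perturbation that $\rho(x)$ is invertible. Choose a positive invertible lift $c$ of $|\rho(x)|^{-1/2}$ in the corner. Then $\rho(cxc)$ is a symmetry. The preimage in the corner of the algebra generated by this symmetry is unital and AF. So $cxc$ is a limit of invertible self-adjoint elements, and hence so is $x$.
\end{nproof}

The algebras $L_{k}$ are nuclear and their union is dense in $L$. In particular, a projection in $\bigcup_{k}L_{k}$ which is full in $L$ is full in $L_{k}$ for all large $k$. We use (i) to write $K_{1}(L_{k})=T_{k}\oplus\Z b_{k}$.

\section{The proof of Theorem \ref{main}}

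Enumerate the primes greater than $3$ as $\ell_{1},\ell_{2},\ldots$. Given a set $S$ of such primes, put $m_{i}:=\ell_{i}$ if $\ell_{i}\in S$, and $m_{i}:=1$ otherwise. We construct one sequence of algebras $A_{n}$, and for each $S$ a sequence of connecting maps.

\bn\label{system}
{\sc The inductive systems.} Recall that $C_{k}$ is a matrix algebra over $C(\T)$. For $\varepsilon\in\Z$ define
\[
\kappa_{k}^{\varepsilon}:L_{k}\to C_{k},\qquad\kappa_{k}^{\varepsilon}(x)(\zeta):=(\ev\circ\rho)(x)(\zeta^{\varepsilon})\quad(\zeta\in\T).
\]
On $K_{1}$, this map annihilates $T_{k}$ and sends $b_{k}$ to the class of winding number $\varepsilon$. If $\rho(x)\in D_{k}$, then $\kappa_{k}^{\varepsilon}(x)$ is a constant function which does not depend on $\varepsilon$. Maps and their matrix amplifications will be denoted by the same symbol.

We shall choose integers $k_{1}<k_{2}<\cdots$ and full projections $P_{n}$ over
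\[
\Lambda_{n}:=\bigoplus_{i=1}^{n}\big(L_{k_{n}}\oplus C(\T)\big),
\]
and put $A_{n}:=P_{n}(\Lambda_{n}\otimes\Kh)P_{n}$. Thus an element of $A_{n}$ has $n$ $L$-components and $n$ circle components. Each $A_{n}$ is separable, nuclear and residually finite-dimensional. We shall also choose full projections $e_{0},e_{1},\ldots$ in $D$ such that every $L$-component $P$ of $P_{n}$ satisfies
\begin{equation}\label{e-budget}
\rho(P)\text{ is a matrix over }D_{k_{n}},\qquad\rho(P)\oplus e_{n-1}\precsim q\ \text{ over }D.
\end{equation}

To begin, use Lemmas \ref{divide} and \ref{extension}(iii) to choose a full projection $e_{0}\in\bigcup_{k}D_{k}$ with $2\cdot e_{0}\precsim q$, and a full lift $Q_{0}\in L$. Take $k_{1}$ so large that $e_{0}\in D_{k_{1}}$ and $Q_{0}$ is full in $L_{k_{1}}$. Put $P_{1}:=(Q_{0},1)$.

Suppose that $A_{1},\ldots,A_{n}$ have been constructed, and that a dense sequence has been fixed in each of them. Suppose also that for $j<n$ we have unital embeddings $\varphi_{j}^{S}:A_{j}\to A_{j+1}$ which depend only on $S\cap\{\ell_{1},\ldots,\ell_{j}\}$. Consider the images in $A_{n}$ of the first $n$ terms of these $n$ sequences, for all $S$. They form a finite set. Choose a unital representation $\sigma_{n}:A_{n}\to M_{d_{n}}$ with $\|\sigma_{n}(a)\|\geq\|a\|-\frac1n$ for all $a$ in this set.

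Next choose a full projection $e_{n}\in\bigcup_{k}D_{k}$ with
\begin{equation}\label{e-small}
(d_{n}+1)\cdot e_{n}\precsim e_{n-1},
\end{equation}
and a full lift $Q_{n}\in L$. Take $k_{n+1}>k_{n}$ so large that $e_{n}\in D_{k_{n+1}}$ and $Q_{n}$ is full in $L_{k_{n+1}}$. With the notation of (\ref{e-eps}), put
\[
\varepsilon_{n,i}:=\varepsilon(m_{i};k_{n},k_{n+1})\qquad(1\leq i\leq n).
\]
Let $\lambda_{n}^{S}$ be the embedding of $\Lambda_{n}$ in a matrix algebra over $\Lambda_{n+1}$ which maps the $i$-th summand into the $i$-th summand by
\[
(x,f)\longmapsto\big(x,\ f\oplus\kappa_{k_{n}}^{\varepsilon_{n,i}}(x)\big).
\]
Its component in the $(n+1)$-st summand is zero. By (\ref{e-budget}), $\lambda_{n}^{S}(P_{n})$ does not depend on $S$. Let $r_{n}$ be the largest rank of its circle components. Let $\tilde{Q}_{n}$ be the full projection over $\Lambda_{n+1}$ which equals $(Q_{n},1_{r_{n}})$ in every summand. Define
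\[
\varphi_{n}^{S}(a):=\lambda_{n}^{S}(a)\oplus\big(\sigma_{n}(a)\otimes\tilde{Q}_{n}\big),\qquad P_{n+1}:=\varphi_{n}^{S}(P_{n}).
\]
The projection $P_{n+1}$ is full and independent of $S$, and it satisfies (\ref{e-budget}) because of (\ref{e-small}). This completes the induction. We set
\[
A_{S}:=\varinjlim(A_{n},\varphi_{n}^{S}).
\]

When $S$ is fixed, we write $a_{n}$ for the image in $A_{n}$ of an element $a$ of an earlier stage. The choice of the $\sigma_{n}$ gives
\begin{equation}\label{e-norm}
\lim_{n\to\infty}\|\sigma_{n}(a_{n})\|=\|a\|.
\end{equation}

\bn
{\sc Simplicity and real rank zero.} The algebra $A_{S}$ is separable, unital and nuclear. It is quasidiagonal, being the closure of an increasing union of residually finite-dimensional algebras. If $0\neq a\in A_{j}$, then $\sigma_{n}(a_{n})\neq0$ for large $n$ by (\ref{e-norm}). So $a_{n+1}$ is full in $A_{n+1}$. Hence $A_{S}$ is simple.

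Let $x\in A_{j}$ be self-adjoint and not invertible, and let $\eta>0$. Apply (\ref{e-norm}) to $g(x)$, where $g$ is a continuous function supported in $(-\eta,\eta)$ with $g(0)=1$. We obtain $n$ such that $\sigma_{N}(x_{N})$ has an eigenvalue in $(-\eta,\eta)$ for every $N\geq n$.

After diagonalizing $\sigma_{n}(x_{n})$, each $L$-component of $x_{n+1}$ takes the form $y\oplus\mu Q_{n}$ with $|\mu|<\eta$. Here $y$ lies in the corner of a projection whose image under $\rho$ is a matrix over $D$. By Lemmas \ref{gap} and \ref{extension}(iv), this component is within $2\eta$ of an invertible self-adjoint element of its corner over $L$. For some $N>n+1$, all these finitely many approximants may be taken over $L_{k_{N}}$.

Each $L$-component of $x_{N}$ is the direct sum of the corresponding component of $x_{n+1}$, if there is one, and of elements with finite spectrum. So it is within $2\eta$ of an invertible self-adjoint element.

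After diagonalizing $\sigma_{N-1}(x_{N-1})$, each circle component of $x_{N}$ is unitarily equivalent to the direct sum of a constant matrix and an element $y\oplus\mu1_{r}$, with $y\in M_{r}(C(\T))$ and $|\mu|<\eta$. Here we use the choice of $r_{N-1}$. The latter element is within $2\eta$ of the invertible self-adjoint matrix
\[
\begin{pmatrix}y&\eta1_{r}\\\eta1_{r}&0\end{pmatrix}.
\]
Thus $x_{N}$ is within $2\eta$ of an invertible self-adjoint element of $A_{N}$, and $A_{S}$ has real rank zero.

\bn\label{V}
{\sc Projections.} Let $p$ be a projection over $A_{n}$. The projections $\varphi_{n}^{S}(p)$ and $\varphi_{n}^{S'}(p)$ have the same $L$-components, and their circle components have the same ranks. Projections over $C(\T)$ are classified by rank. So $V(\varphi_{n}^{S})$ does not depend on $S$, and continuity of $V$ proves \ref{main}(i).

\bn\label{K1}
{\sc The group $K_{1}$.} Let $z_{n,i}$ be the generator of $K_{1}$ of the $i$-th circle in $\Lambda_{n}$, and let $b_{n,i}$ be the class $b_{k_{n}}$ in the $i$-th copy of $L_{k_{n}}$. As $P_{n}$ is full,
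\[
K_{1}(A_{n})=\bigoplus_{i=1}^{n}\big(T_{k_{n}}\oplus\Z b_{n,i}\oplus\Z z_{n,i}\big).
\]
The summand $\sigma_{n}\otimes\tilde{Q}_{n}$ induces zero on $K_{1}$. So $\varphi_{n}^{S}$ acts on each copy of $T_{k_{n}}$ by the natural map to $T_{k_{n+1}}$. By (\ref{e-b}), it acts on the other generators by
\begin{equation}\label{e-matrix}
b_{n,i}\mapsto3^{k_{n+1}-k_{n}}b_{n+1,i}+\varepsilon_{n,i}z_{n+1,i},\qquad z_{n,i}\mapsto z_{n+1,i}.
\end{equation}
Comparing this with (\ref{e-eps}), we find
\[
K_{1}(A_{S})=\bigoplus_{i=1}^{\infty}(T\oplus G_{m_{i}}),
\]
where $b_{n,i}$ and $z_{n,i}$ correspond to $g_{k_{n}}$ and $z$ in $G_{m_{i}}$.

\bn
{\sc The small classes.} We claim that
\begin{equation}\label{e-Ks}
\Ks(A_{S})=\bigoplus_{i=1}^{\infty}(T\oplus\Z z).
\end{equation}
A small class is represented by a unitary of $A_{S}$, hence by a unitary $v$ of some $A_{n}$. By (\ref{e-budget}) and Proposition \ref{corners}(i), the image under $\rho$ of each $L$-component of $v$ has its class in $T$. Since $K_{1}(C_{k_{n}})\to K_{1}(C)$ is injective, the coefficient of each $b_{n,i}$ in $[v]$ is zero. This proves one inclusion.

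For the other, let $p\in A_{S}\otimes\Kh$ be a nonzero projection and fix $i$. We may assume that $p$ is a matrix over some $A_{j}$. By (\ref{e-norm}) there is $n\geq\max\{i,j\}$ with $\sigma_{n}(p_{n})\neq0$. If $f\in M_{d_{n}}$ is a minimal projection, then $p':=0\oplus(f\otimes\tilde{Q}_{n})\in A_{n+1}$ satisfies $p'\precsim p_{n+1}$. The $i$-th circle component of $p'$ is nonzero, so the $i$-th copy of $z$ lies in $K_{1}(A_{S};p)$.

Now let $x\in T$. By Proposition \ref{corners}(ii), $x$ is the class of a unitary in $e_{n}Be_{n}$. We may take this unitary in $e_{n}B_{k_{N}}e_{n}$ for some $N>n$, and its class there lies in $T_{k_{N}}$. By Lemma \ref{extension}(ii) it lifts to a unitary of $Q_{n}L_{k_{N}}Q_{n}$. The $i$-th $L$-component of $p'_{N}$ contains $f\otimes Q_{n}$ as a direct summand. So the $i$-th copy of $x$ also lies in $K_{1}(A_{S};p)$. This proves (\ref{e-Ks}).

Together with (\ref{e-G}), we obtain $K_{1}(A_{S})/\Ks(A_{S})\cong\bigoplus_{i}\Z[\frac13]\neq0$ and
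\[
\Delta(A_{S})\cong\bigoplus_{i=1}^{\infty}G_{m_{i}}\Big/\Big(\Z z+\bigcap_{j}3^{j}G_{m_{i}}\Big)\cong\bigoplus_{i=1}^{\infty}\Z/m_{i}=\bigoplus_{\ell\in S}\Z/\ell.
\]
This is \ref{main}(iii).

\bn
{\sc The $KK$-equivalences.} We work in the triangulated category $KK$ (cf.\ \cite{MN}) and write Kasparov products as compositions. Put $\Sigma:=C_{0}(\R)$. Then $C(\T)\cong\C\oplus\Sigma$ in $KK$, and there are no nonzero morphisms between $\C$ and $\Sigma$ in either direction. Let $O_{n}:=\Sigma^{\oplus2n}$.

The classes $b_{n,i}$ and $z_{n,i}$ define a morphism $\iota_{n}\in KK(O_{n},A_{n})$. In the other direction, use the Morita equivalence of $A_{n}$ with $\Lambda_{n}$, apply $\ev\circ\rho$ to each copy of $L_{k_{n}}$, and project each of the resulting $2n$ circle algebras onto its summand $\Sigma$. This defines $\pi_{n}\in KK(A_{n},O_{n})$ with $\pi_{n}\iota_{n}=\mathrm{id}$. Let $\mu_{n}^{S}\in KK(O_{n},O_{n+1})$ be the integer matrix given by (\ref{e-matrix}). We have
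\begin{equation}\label{e-KK}
\varphi_{n}^{S}\iota_{n}=\iota_{n+1}\mu_{n}^{S},\qquad\pi_{n+1}\varphi_{n}^{S}=\mu_{n}^{S}\pi_{n},\qquad\varphi_{n}^{S}-\varphi_{n}^{S'}=\iota_{n+1}(\mu_{n}^{S}-\mu_{n}^{S'})\pi_{n}.
\end{equation}
The first identity is (\ref{e-matrix}). For the second, the summand $\sigma_{n}\otimes\tilde{Q}_{n}$ contributes nothing, because $KK(M_{d_{n}},\Sigma)=0$. The summand $\lambda_{n}^{S}$ descends to a map between the circle algebras used to define $\pi_{n}$ and $\pi_{n+1}$, and a morphism from a circle algebra to $\Sigma$ is determined by its effect on $K_{1}$. The third identity holds because the endomorphism of $C(\T)$ induced by $\zeta\mapsto\zeta^{\varepsilon}$ has class $1\oplus\varepsilon$ on $\C\oplus\Sigma$.

Since $\pi_{n}\iota_{n}=\mathrm{id}$, there is a decomposition $A_{n}\cong Z_{n}\oplus O_{n}$ in $KK$, where $Z_{n}$ is the kernel of $\pi_{n}$. It does not depend on $S$. By (\ref{e-KK}), $\varphi_{n}^{S}$ takes the form $\psi_{n}\oplus\mu_{n}^{S}$, with $\psi_{n}$ independent of $S$.

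The limit of an inductive system of separable nuclear $C^{*}$-algebras is its homotopy colimit in $KK$, that is, the cone of the morphism $\mathrm{id}-\mathrm{shift}$ on the direct sum of the terms \cite[Section 2.4]{MN}. Consequently
\[
A_{S}\cong Z\oplus O^{S}\quad\text{in }KK,
\]
where $Z$ and $O^{S}$ are the homotopy colimits of $(Z_{n},\psi_{n})$ and $(O_{n},\mu_{n}^{S})$. The object $O^{S}$ is in the bootstrap class. It has $K_{0}(O^{S})=0$ and
\[
K_{1}(O^{S})=\bigoplus_{i=1}^{\infty}G_{m_{i}}\cong\bigoplus_{i=1}^{\infty}\big(\Z[\tfrac13]\oplus\Z\big).
\]
By the UCT for the bootstrap class \cite{RS}, $O^{S}\cong O^{S'}$. The direct sum of such an isomorphism with $\mathrm{id}_{Z}$ is a $KK$-equivalence between $A_{S}$ and $A_{S'}$. On $K_{0}$ it induces the identity of $K_{0}(Z)=\varinjlim K_{0}(A_{n})$, which is the isomorphism obtained from \ref{V}. This proves \ref{main}(ii), and with it the theorem.\hfill\rule[-.2ex]{.25em}{1.8ex}

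\end{document}
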